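\documentclass[letterpaper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{enumitem}
\setenumerate[1]{label={\alph*)}}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\totalK}{\underline{K}}
\newcommand{\ca}{$C^*$-algebra}
\newcommand{\sh}{$*$-homomorphism}
\newcommand{\Hb}{{\mathcal{H}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\M}{{\mathcal{M}}}
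\newcommand{\Q}{{\mathcal{Q}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\Nbar}{{\overline{\mathbb{N}}}}
\newcommand{\Oinf}{{\mathcal{O}_\infty}}
\newcommand{\Otwo}{{\mathcal{O}_2}}

\title{The Kirchberg--Phillips theorem by comparison of projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the Kirchberg--Phillips theorem. Embeddings of a separable nuclear $C^*$-algebra into a simple purely infinite one are encoded as projections in a single relative commutant. Existence and uniqueness then both follow from Cuntz's classification of full, properly infinite projections by $K_0$. The proof uses neither a stable uniqueness theorem nor Kirchberg's Geneva theorems. The latter come out as corollaries, including the $\mathcal O_2$-embedding theorem for all separable exact $C^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

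A \emph{Kirchberg algebra} is a separable, nuclear, simple, purely infinite \ca. Kirchberg (\cite{Kir}) and Phillips (\cite{Phi}) showed that those which satisfy the universal coefficient theorem (UCT) are determined by their $K$-theory. As usual in the Elliott program, the substance of the result is a classification of \sh s. The purpose of this paper is to reduce that classification to a much older fact, proved by Cuntz in \cite{Cun81}: full, properly infinite projections are classified by their $K_0$-classes.

\subsection*{Purely infinite classification}
The two original proofs start from Kirchberg's \emph{Geneva theorems} on embeddings into $\Otwo$ and on tensor products with $\Otwo$ and $\Oinf$ (\cite{KP}). The later proofs of Dadarlat--Eilers (\cite{DE}) and Gabe (\cite{GabeInf}) draw on these theorems too, together with a stable uniqueness theorem for $KK$-theory.

Bouwen and Gabe (\cite{BG}) discovered that classification can come first, with the nuclear Geneva theorems as consequences. Modeling their argument on the stably finite classification in \cite{CGSTW}, they build an extension of a von Neumann algebra from a state on the codomain, pass to separable subextensions, and classify lifts. This requires the Elliott--Kucerovsky theorem (\cite{EK}), unital extension groups, and a $KK$-uniqueness theorem resting on a $K_1$-injectivity result from \cite{LN}. Szab\'o has since proved $KK$-uniqueness in general (\cite{Sza}), which removes the special hypotheses from that step. The proof below needs none of these tools.

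\subsection*{Maps as projections}
Let $A$ and $B$ be unital, with $A$ separable and nuclear and $B$ simple and purely infinite. At the outset we do not know that $A$ embeds into $B$. It does, however, act on a Hilbert space, and hence on $B\otimes\K$ by multipliers. We study
\begin{equation}
    C_B := (B\otimes\K)_\infty\cap A',
\end{equation}
the algebra of bounded sequences in $B\otimes \K$ which asymptotically commute with $A$, modulo null sequences. Compressing $A$ by a projection in $C_B$ gives an approximate \sh\ into $B\otimes\K$. The proof has three steps.

First, pure infiniteness of $B$ implies that $C_B$ contains full, properly infinite projections, and that every projection whose compression is asymptotically isometric is of this kind (\S\ref{sec:commutant}). Second, an index map $KK(A,B)\to K_0(C_B)$ sends the class of a \sh\ to the class of a projection which compresses $A$ to it (\S\ref{sec:index}). Third, we apply Cuntz's theorem in $C_B$ (\S\ref{sec:classification}). It shows that embeddings with the same index are approximately unitarily equivalent. It also realizes the index of any $KK$-class by a projection which is equivalent to all of its subsequences, and such a projection comes from a genuine \sh.

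\subsection*{The main results}
Call an element of $KK(A,B)$, $KL(A,B)$ or $\Hom_\Lambda(\totalK(A),\totalK(B))$ \emph{unital} if it sends $[1_A]_0$ to $[1_B]_0$.

\begin{introthm}[Classification of unital embeddings]\label{intro:KL}
    Suppose that $A$ and $B$ are unital \ca s, $A$ is separable and nuclear, and $B$ is simple and purely infinite.
    \begin{enumerate}
        \item Existence: every unital element of $KL(A,B)$ is the class of a unital embedding $A\to B$.
        \item Uniqueness: two unital embeddings $A\to B$ have the same class in $KL(A,B)$ if and only if they are approximately unitarily equivalent.
    \end{enumerate}
\end{introthm}

Under the UCT this gives the main theorem of Bouwen and Gabe (\cite[Theorem B]{BG}), which consists of parts a) and c) below.

\begin{introthm}[Kirchberg--Phillips]\label{intro:KP}
    Let $A$ and $B$ be as in Theorem \ref{intro:KL}, with $B$ separable.
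    \begin{enumerate}
        \item If $A$ satisfies the UCT, then total $K$-theory gives a bijection from the approximate unitary equivalence classes of unital embeddings $A\to B$ onto the unital elements of $\Hom_\Lambda(\totalK(A),\totalK(B))$.
        \item If $A$ and $B$ are Kirchberg algebras, then every invertible unital element of $KK(A,B)$ has the same $KL$-class as some isomorphism $A\to B$.
        \item If $A$ and $B$ are Kirchberg algebras satisfying the UCT, then every isomorphism $(K_*(A),[1_A]_0)\to(K_*(B),[1_B]_0)$ comes from an isomorphism $A\to B$. Thus $A\cong B$ precisely when these invariants are isomorphic.
    \end{enumerate}
\end{introthm}

\begin{introcor}[The Geneva theorems]\label{intro:Geneva}
    For a unital, separable \ca\ $A$, the following hold.
    \begin{enumerate}
        \item If $A$ is exact, then it embeds unitally into $\Otwo$.
        \item If $A$ is simple and nuclear, then $A\otimes\Otwo\cong\Otwo$.
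        \item If $A$ is a Kirchberg algebra, then $A\otimes\Oinf\cong A$.
    \end{enumerate}
\end{introcor}

All of these statements are known, and the contribution of this paper is the proof. It reaches somewhat further than that of \cite{BG}, where embeddings are classified by a quotient of $KL$, the $KK$-equivalence in Theorem \ref{intro:KP}.b) has to come from a \sh, and Corollary \ref{intro:Geneva}.a) is obtained for nuclear $A$. We do not treat the finer classification up to asymptotic unitary equivalence found in \cite{Kir,Phi,GabeInf}, and the classification of lifts in \cite{BG} is bypassed rather than reproved.

The results quoted in the proof of Theorem \ref{intro:KL} are textbook material, and are stated in \S\ref{sec:prelim}. The two deepest are Kasparov's version of Voiculescu's theorem and his description of $KK$ by operator homotopies.

\subsection*{Origins of the ideas}
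Describing classes of \sh s by the $K$-theory of a relative commutant goes back to Kirchberg (\cite{Kir}), and Gabe proves uniqueness of $\Otwo$-stable maps by comparing projections in such a commutant (\cite{GabeTwo}). A version of $C_B$ with a continuous parameter appears in the work of Dadarlat, Willett and Wu on localization algebras (\cite{DWW}), where its $K$-theory is identified with $KK$-theory. Willett and Yu (\cite{WY}) describe $KL$ by almost commuting projections. Section \ref{sec:index} is a discrete form of the small part of their theory that we need. Other borrowed arguments are credited where they occur. What appears to be new is the use of Cuntz's theorem in the commutant of a Hilbert space representation. It replaces both the reference embedding through $\Otwo$ and the stable uniqueness theorem.

\section{Preliminaries}\label{sec:prelim}

Unital \ca s are assumed to be non-zero. For a \ca\ $D$, we write $D_\infty:=\ell^\infty(D)/c_0(D)$, and $D_\omega$ for the ultrapower along a free ultrafilter $\omega$. Both contain $D$ as constant sequences. Projections and unitaries in $D_\infty$ lift to sequences of projections and unitaries. A partial isometry between two projections with given lifts $(p_n)_n$ and $(q_n)_n$ of this kind has a lift $(v_n)_n$ with $v_n^*v_n=p_n$ and $v_nv_n^*=q_n$ for all large $n$. We write $\sim$ and $\precsim$ for Murray--von Neumann equivalence and subequivalence, and $\approx_u$ for approximate unitary equivalence.

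A map is \emph{nuclear} if it is a point-norm limit of maps which factor through matrix algebras by completely positive maps. We use exactness of a \ca\ in the form that its faithful representations are nuclear (\cite[Theorem 3.9.1]{BO}). For nuclear \ca s this is immediate.

\subsection{Projections, states and pure infiniteness}
For brevity, call a non-zero projection $p\in D$ \emph{large} if it generates $D$ as a closed ideal and $p\oplus p\precsim p$. In that case $q\precsim p$ for every projection $q$ in a matrix algebra over $D$.

\begin{thm}[Cuntz; {\cite{Cun81}, \cite[Proposition 4.1.4]{Ror}}]\label{thm:Cuntz}
    If a \ca\ $D$ contains a large projection, then every element of $K_0(D)$ is the class of a large projection, and any two large projections with the same class are Murray--von Neumann equivalent.\footnote{No countability assumption is needed: $D$ is the directed union of the separable subalgebras in which the given projections are large.}
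\end{thm}

If $N$ is simple and purely infinite, then so are $M_k(N)$, $N\otimes\K$ and $N_\omega$ (\cite[Propositions 4.1.8 and 6.2.6]{Ror}). We also use the following three facts.

\begin{prop}\label{prop:standard}\leavevmode
    \begin{enumerate}
        \item \textup{(\cite[Lemma 4.1.7]{Ror})} If $N$ is simple and purely infinite, $c,d\in N_+$ and $\|c\|=1$, then $d=r^*cr$ for some $r\in N$ with $\|r\|\leq\|d\|^{1/2}+1$.
        \item \textup{(Glimm's lemma; \cite[Lemma 11.2.1]{Dix})} If a unital $C^*$-subalgebra $G\subseteq B(\Hb)$ contains no non-zero compact operator, then every state on $G$ is a weak-$*$ limit of vector states.
        \item \textup{(Excision; \cite{AAP}, \cite[Theorem 1.4.10]{BO})} For a pure state $\mu$ on a \ca\ $N$, there is a net of positive elements $c_\lambda\in N$ of norm one with $\|c_\lambda bc_\lambda-\mu(b)c_\lambda^2\|\to0$ for all $b\in N$.
    \end{enumerate}
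\end{prop}

\subsection{$KK$- and $KL$-theory}\label{sec:KK}
For the rest of the paper, $A$ is a unital, separable \ca\ and $(a_j)_{j\geq 1}$ is a dense sequence in its unit ball. Fix a faithful unital representation $\pi:A\to B(\Hb)$ of infinite multiplicity on a separable Hilbert space, and put $\K:=\K(\Hb)$. For a unital \ca\ $B$, let
\begin{equation}
    \K_B:=B\otimes\K,\qquad \M_B:=\M(\K_B),\qquad \Q_B:=\M_B/\K_B.
\end{equation}
Thus $\K_B$ and $\M_B$ are the compact and the adjointable operators on the Hilbert module $\Hb_B:=\Hb\otimes B$. We view $B$ as a corner of $\K_B$ by means of a rank-one projection. We view $\pi$ as a map into $1_B\otimes B(\Hb)\subseteq\M_B$, and usually write $a$ for $\pi(a)$.

A \emph{representation} will mean a unital representation of $A$ on a countably generated Hilbert $B$-module, possibly zero. The sums of $m$ copies and of countably many copies of $\rho$ are denoted by $\rho^m$ and $\rho^\infty$.

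\begin{thm}[Kasparov; {\cite[Theorem 6]{Kas}}]\label{thm:Kasparov}
    Suppose $A$ is nuclear and $\sigma$ is a representation on $X$. There are unitaries $U_n:X\oplus\Hb_B\to\Hb_B$ such that, for each $a\in A$, the operators $U_n(\sigma\oplus\pi)(a)U_n^*-\pi(a)$ are compact and tend to zero in norm.\footnote{This is usually stated for $X=\Hb_B$. In general, apply that case to $\sigma\oplus\pi$, using $X\oplus\Hb_B\cong\Hb_B$ and $\pi\oplus\pi\cong\pi$.}
\end{thm}

We use the Fredholm picture of $KK$. A \emph{cycle} $(\rho_0,\rho_1,v)$ consists of representations $\rho_i$ on modules $X_i$ and an adjointable operator $v:X_0\to X_1$ which, modulo compact operators, is a unitary intertwining $\rho_0$ with $\rho_1$. It is \emph{degenerate} if $v$ is exactly a unitary intertwiner. An \emph{operator homotopy} is a path of cycles in which the representations are fixed and $v$ varies norm-continuously. Every element of $KK(A,B)$ is the class of a cycle. Two cycles have the same class if and only if, after adding degenerate cycles, they are operator homotopic up to isomorphism (\cite[\S17 and Theorem 18.5.3]{Bla}). The class $[\varphi]$ of a \sh\ $\varphi:A\to\K_B$ is that of $(\varphi,0,0)$, where $\varphi$ acts on $\varphi(1)\Hb_B$.

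Let $\Nbar:=\N\cup\{\infty\}$, and write $\kappa_n\in KK(A,B)$ for the value of $\kappa\in KK(A,C(\Nbar,B))$ at $n\in\Nbar$. As in \cite{Dad,CGSTW,BG}, $KL(A,B)$ is the quotient group of $KK(A,B)$ in which $\alpha$ and $\beta$ are identified when there is a $\kappa$ with
\begin{equation}\label{eq:KL}
    \kappa_n=\alpha\quad(n\in\N),\qquad \kappa_\infty=\beta.
\end{equation}
By continuity of $K$-theory, evaluation gives an isomorphism
\begin{equation}\label{eq:K0}
    K_0(C(\Nbar,B))\cong C(\Nbar,K_0(B)),
\end{equation}
where $K_0(B)$ is discrete. In particular, the action of $KK(A,B)$ on $K_0$ factors through $KL(A,B)$. For separable algebras the Kasparov product descends to $KL$, since products with a fixed class, tensored with $C(\Nbar)$ where necessary, commute with evaluation.

The last quoted result serves only to translate Theorem \ref{intro:KL} into $K$-theory.

\begin{thm}\label{thm:UCT}
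    Suppose $A$ satisfies the UCT and $B$ is separable.
    \begin{enumerate}
        \item \textup{(\cite{DL,Dad}; see \cite[Theorem 8.5]{CGSTW})} The natural map $KL(A,B)\to\Hom_\Lambda(\totalK(A),\totalK(B))$ is an isomorphism.
        \item \textup{(\cite[Proposition 7.3]{RS})} If $B$ also satisfies the UCT, then every isomorphism $K_*(A)\to K_*(B)$ is induced by an invertible element of $KK(A,B)$.
    \end{enumerate}
\end{thm}

\section{The commutant extension}\label{sec:commutant}

\subsection{Construction}
For a unital \ca\ $B$, define
\begin{equation}
    C_B:=(\K_B)_\infty\cap A'\subseteq(\M_B)_\infty.
\end{equation}
Fix an approximate unit $(h_n)_n$ of positive contractions for $\K$ which is quasicentral for $A$. It is also an approximate unit for $\K_B$, and it defines an element $h\in C_{\mathbb C}\subseteq C_B$.

Two kinds of maps act on these algebras. A unital \sh\ $f:B\to D$ induces a \sh\ $\M_B\to\M_D$ which fixes $B(\Hb)$ and carries $\K_B$ into $\K_D$. Hence it induces a map $f:C_B\to C_D$ fixing $C_{\mathbb C}$. A \emph{reparametrization} is a map $\eta:\N\to\N$ with $\eta(n)\geq n$ for all $n$. It acts on sequence algebras, and on $C_B$, by $\eta^*((x_n)_n):=(x_{\eta(n)})_n$.

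The next lemma and its corollary are a form of Kirchberg's $\sigma$-ideal argument (\cite{KirAbel}).

\begin{lemma}\label{lem:localunit}
    For every countable set $S\subseteq(\K_B)_\infty$, there is a positive contraction $e\in C_{\mathbb C}$ such that $\eta^*(e)x=x$ for all $x\in S$ and all reparametrizations $\eta$. In particular, $ex=x$.
\end{lemma}
\begin{proof}
Represent the elements of $S$ by sequences $(x^{(j)}_n)_n$. For each $k$, choose $e_k\in\{h_m\mid m\geq k\}$ with $\|(1-e_k)x^{(j)}_n\|<1/k$ for all $j,n\leq k$. Then $e:=(e_k)_k$ lies in $C_{\mathbb C}$, and $\|(1-e_{\eta(n)})x_n^{(j)}\|<1/n$ whenever $n\geq j$.
\end{proof}

\begin{cor}\label{cor:extension}
    Let $B$ be a unital \ca.
    \begin{enumerate}
        \item The following sequence, which we call the \emph{commutant extension}, is exact:
        \begin{equation}\label{eq:extension}
            0\longrightarrow C_B\longrightarrow(\M_B)_\infty\cap A'\longrightarrow(\Q_B)_\infty\cap A'\longrightarrow0.
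        \end{equation}
        \item The maps $\eta^*:C_B\to C_B$ and $f:C_B\to C_D$ above, and the inclusion $C_B\subseteq(\K_B)_\infty$, send large projections to large projections.
    \end{enumerate}
\end{cor}
\begin{proof}
a) Only surjectivity needs an argument. Lift an element of $(\Q_B)_\infty\cap A'$ to $x\in(\M_B)_\infty$, and apply Lemma \ref{lem:localunit} to the commutators $[x,a_j]\in(\K_B)_\infty$. Then $(1-e)x$ is another lift, and $[(1-e)x,a_j]=(1-e)[x,a_j]=0$ for all $j$.

b) By Lemma \ref{lem:localunit}, the range of each of these maps generates the codomain as an ideal. Any \sh\ with this property preserves largeness.
\end{proof}

\subsection{Comparison in the commutant}
Pure infiniteness enters the proof through the following lemma. It is a variant of a lemma of Kirchberg (see \cite[\S1]{KP}), and is proved by his method.

\begin{lemma}\label{lem:inner}
    Let $N$ be simple and purely infinite, $G\subseteq\M(N)$ a unital $C^*$-subalgebra and $\theta:G\to N$ a nuclear map. Then $\theta$ is a point-norm limit of maps of the form $g\mapsto z^*gz$ with $z\in N$.
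\end{lemma}
\begin{proof}
We may assume that $\theta=\tau\circ\sigma$ for completely positive maps $\sigma:G\to M_k$ and $\tau:M_k\to N$. Let $\mu$ be a pure state on $N$, and let $\M(N)$ act on its GNS space, with cyclic vector $\xi$. As $N$ is simple and not an algebra of compact operators, the action is faithful and $N$ contains no non-zero compact operator. Neither does $G$, because a compact $g\in G$ satisfies $gN=0$.

The functional $(g_{ij})_{i,j}\mapsto\sum_{i,j}\sigma(g_{ij})_{ij}$ on $M_k(G)$ is positive, since $\sigma$ is completely positive. By Glimm's lemma it is a weak-$*$ limit of vector functionals, and by cyclicity we may use vectors of the form $(b_1\xi,\dots,b_k\xi)$ with $b_i\in N$. This says that $\sigma$ is a point-norm limit of maps $g\mapsto(\mu(b_i^*gb_j))_{i,j}$. We may therefore assume that
\begin{equation}
    \theta(g)=\sum_{i,j=1}^k\mu(b_i^*gb_j)\,\tau(e_{ij})\quad(g\in G).
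\end{equation}

Let $(c_\lambda)_\lambda$ excise $\mu$. The matrix $T:=(\tau(e_{ij}))_{i,j}\in M_k(N)$ is positive. Apply Proposition \ref{prop:standard}.a) in $M_k(N)$ to $c_\lambda^2\oplus0$ and $T$, and let $r_{\lambda,1},\dots,r_{\lambda,k}$ be the first row of the resulting matrix. Then $r_{\lambda,i}^*c_\lambda^2r_{\lambda,j}=\tau(e_{ij})$ and $\|r_{\lambda,i}\|\leq\|T\|^{1/2}+1$. With $z_\lambda:=\sum_ib_ic_\lambda r_{\lambda,i}$, we get for all $g\in G$
\begin{equation}
    z_\lambda^*gz_\lambda-\theta(g)=\sum_{i,j=1}^k r_{\lambda,i}^*\big(c_\lambda b_i^*gb_jc_\lambda-\mu(b_i^*gb_j)c_\lambda^2\big)r_{\lambda,j}\longrightarrow0.\qedhere
\end{equation}
\end{proof}

\begin{defn}
    A positive contraction $x=(x_n)_n\in C_B$ is \emph{faithful} if $\lim_{n\to\infty}\|x_na\|=\|a\|$ for all $a\in A$.
\end{defn}

For example, $h$ is faithful. Faithful elements dominate all others, in the following strong sense.

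\begin{prop}\label{prop:comparison}
    Suppose $A$ is exact and $B$ is unital, simple and purely infinite. If $x,y\in C_B$ are positive contractions and $x$ is faithful, then there is a $z\in C_B$ with $xz=z$ and $z^*z=y$.
\end{prop}
\begin{proof}
Lift $x$ and $y$ to sequences $(x_n)_n$ and $(y_n)_n$ of positive contractions, and set
\begin{equation}
    \delta_n:=\inf\Big\{\|(1-x_n)z\|+\sum_{j=1}^\infty2^{-j}\|z^*a_jz-y_na_j\|\ \Big|\ z\in\K_B,\ \|z\|\leq2\Big\}.
\end{equation}
We claim that $\delta_n\to0$. It is enough to prove this along an arbitrary free ultrafilter $\omega$. The algebra $N:=(\K_B)_\omega$ is simple and purely infinite, and $B(\Hb)$ acts on it by multipliers. For the proof of the claim, let $x$ and $y$ denote their images in $N$, so that $\|xa\|=\|a\|$ for all $a\in A$.

Let $G:=C^*(A,x)\subseteq\M(N)$, and let $J$ be the ideal of $G$ generated by the central element $1-x$. Every $g\in J$ satisfies $x^mg\to0$ as $m\to\infty$, whereas a positive $a\in A$ of norm one satisfies $\|x^ma\|=\|xa^{1/m}\|^m=1$. Hence $A\cap J=0$, and so $A\to G/J$ is an isomorphism. In other words, there is a \sh\ $\chi:G\to A$ with $\chi|_A=\id_A$ and $\chi(x)=1$. The map
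\begin{equation}
    \theta:G\to N:g\mapsto y^{1/2}\pi(\chi(g))y^{1/2}
\end{equation}
is nuclear, because $\pi:A\to B(\Hb)$ is. It satisfies $\theta(1-x)=0$ and $\theta(a)=ya$ for $a\in A$.

Given $0<\varepsilon<1$ and $k\in\N$, Lemma \ref{lem:inner} provides $z\in N$ with $\|z^*gz-\theta(g)\|<\varepsilon$ for $g\in\{1,1-x,a_1,\dots,a_k\}$. Then $\|z\|\leq2$ and $\|(1-x)z\|^2\leq\|z^*(1-x)z\|<\varepsilon$. Lifting $z$ to a sequence bounded by $2$ gives $\lim_{n\to\omega}\delta_n\leq\varepsilon^{1/2}+\varepsilon+5\cdot2^{-k}$. This proves the claim.

By the claim, there is a $z\in(\K_B)_\infty$ with $xz=z$ and $z^*az=ya$ for all $a\in A$. In particular $z^*z=y$. Finally, $z\in C_B$, because $y$ commutes with $A$ and so
\begin{equation}
    [a,z]^*[a,z]=z^*a^*az-(z^*a^*z)a-a^*(z^*az)+a^*(z^*z)a=0\quad(a\in A).\qedhere
\end{equation}
\end{proof}

To produce a projection in $C_B$, we use the scaling element construction of Blackadar and Cuntz (\cite{BC}).

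\begin{prop}\label{prop:large}
    Suppose $A$ is exact and $B$ is unital, simple and purely infinite. Then $C_B$ contains a faithful projection, and every faithful projection in $C_B$ is large.
\end{prop}
\begin{proof}
As $\pi$ has infinite multiplicity, there are isometries $s_1,s_2\in B(\Hb)\cap A'$ with orthogonal ranges. They multiply $C_B$ into itself. The elements $x_i:=s_ihs_i^*$ are faithful and orthogonal. By Lemma \ref{lem:localunit}, there is a positive contraction $e\in C_B$ with $ex_i=x_i$ for $i=1,2$. By Proposition \ref{prop:comparison}, there is a $z\in C_B$ with $x_1z=z$ and $z^*z=e$. Then $(1-e)z=0$, so
\begin{equation}
    v:=z+(1-e)^{1/2}\in 1+C_B
\end{equation}
is an isometry, and $p:=1-vv^*$ is a projection in $C_B$. Since $x_2z=x_2x_1z=0$ and $x_2(1-e)=0$, we have $x_2v=0$. Hence $x_2p=x_2$, and $p$ is faithful because $x_2$ is.

Now let $p$ be any faithful projection. By Proposition \ref{prop:comparison}, every positive contraction $y\in C_B$ has the form $z^*z$ with $z=pz\in C_B$. Thus $p$ is full, and the choice $y=s_1ps_1^*+s_2ps_2^*$ gives $p\oplus p\precsim p$.
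\end{proof}

\subsection{Projections representing maps}

\begin{defn}\label{def:represents}
    A projection $p\in C_B$ \emph{represents} a \sh\ $\varphi:A\to\K_B$ if there is a $w\in(\K_B)_\infty$ such that
    \begin{equation}
        ww^*=p,\qquad w^*w=\varphi(1),\qquad aw=w\varphi(a)\quad(a\in A).
    \end{equation}
\end{defn}

\begin{lemma}\label{lem:represents}
    Suppose $p\in C_B$ represents $\varphi:A\to\K_B$.
    \begin{enumerate}
        \item A projection $p'\in C_B$ represents $\varphi$ if and only if $p'\sim p$ in $C_B$.
        \item If $\varphi$ is injective, then $p$ is faithful. If $p$ is full, then $\varphi$ is injective.
        \item If $p$ also represents $\psi$, and both are unital maps $A\to B$, then $\varphi\approx_u\psi$.
    \end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be as in the definition.

a) If $p'$ represents $\varphi$ by means of $w'$, then $w'w^*$ commutes with $A$ and is a partial isometry from $p$ to $p'$. Conversely, if $v\in C_B$ is such a partial isometry, then $p'$ represents $\varphi$ by means of $vw$.

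b) We have $\varphi(a)=w^*paw$, so any lift $(p_n)_n$ of $p$ satisfies $\liminf_n\|p_na\|\geq\|\varphi(a)\|$. This gives the first assertion. If $\varphi(a)=0$, then $\{c\in C_B\mid ac=0\}$ is an ideal containing $p$. When $p$ is full, this ideal contains $h$, and so $a=0$.

c) If $p$ represents $\psi$ by means of $w'$, then $u:=(w')^*w$ is a unitary in the corner $B_\infty$ with $u\varphi(a)=\psi(a)u$ for all $a\in A$. Lift it to a sequence of unitaries in $B$.
\end{proof}

\section{The index of a $KK$-class}\label{sec:index}

In this section $A$ is nuclear, and $B$ is an arbitrary unital \ca.

\subsection{Paschke duality}
We need the description of $KK(A,B)$ as the $K_1$-group of
\begin{equation}
    P_B:=\Q_B\cap A'.
\end{equation}
It is classical (\cite{Pas,Val,Tho}). We include the proof, both to fix the form of the isomorphism and to show that it needs nothing beyond \S\ref{sec:KK}.

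Write $[\rho,v]$ for the class of a cycle $(\rho,\rho,v)$. If a unitary $U$ intertwines two representations $\rho$ and $\rho'$ modulo compact operators, then
\begin{equation}\label{eq:perturb}
    [\rho,v]=[\rho',UvU^*].
\end{equation}
Indeed, we may assume that $U=1$. Scalar rotation matrices then commute with $\rho\oplus\rho'$ modulo compact operators, and conjugating by them gives an operator homotopy from $v\oplus1$ to $1\oplus v$.

\begin{prop}[Paschke duality]\label{prop:Paschke}
    There is an isomorphism $\Theta:K_1(P_B)\to KK(A,B)$ such that $\Theta([u]_1)=[\pi^m,v]$ whenever $v\in M_m(\M_B)$ lifts a unitary $u\in M_m(P_B)$. It is natural for unital \sh s in the variable $B$.
\end{prop}
\begin{proof}
Two lifts of $u$ are joined by a line segment of lifts, and paths in $M_m(P_B)$ lift to paths in $M_m(\M_B)$. The formula respects direct sums and sends $1$ to a degenerate cycle. It therefore defines a homomorphism, which is visibly natural.

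For surjectivity, take a cycle $(\rho_0,\rho_1,v)$ and put $\rho:=\rho_0^\infty\oplus\rho_1^\infty\oplus\pi$. Adding $(\rho,\rho,1)$ gives a cycle isomorphic to one of the form $(\rho,\rho,v')$. Its class is in the range of $\Theta$ by Theorem \ref{thm:Kasparov} and \eqref{eq:perturb}.

For injectivity, suppose $[\pi^m,v]=0$. Every degenerate cycle is isomorphic to one of the form $(\sigma,\sigma,1)$. Hence, for some $\rho=\pi^m\oplus\sigma$, the operator $v\oplus1$ is operator homotopic to a unitary $w$ commuting with $\rho(A)$. Now
\begin{equation}
    w\oplus1\oplus1\oplus\cdots=(w\oplus w^*\oplus w\oplus w^*\oplus\cdots)(1\oplus w\oplus w^*\oplus w\oplus\cdots).
\end{equation}
Each factor is connected to $1$ through unitaries commuting with $\rho^\infty(A)$, by using one path from $w\oplus w^*$ to $1$ in every block. After enlarging $\sigma$, we may thus assume that $v\oplus1$ is operator homotopic to $1$ and that $\pi$ is a summand of $\sigma$. By Theorem \ref{thm:Kasparov}, $\sigma$ is then unitarily equivalent to $\pi$ modulo compact operators. This turns the homotopy into a path of unitaries from $u\oplus1$ to $1$ in $M_{m+1}(P_B)$.
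\end{proof}

\subsection{The index map}

\begin{defn}
    The homomorphism $\ind:KK(A,B)\to K_0(C_B)$ is the composition
    \begin{equation}
        KK(A,B)\xrightarrow{\Theta^{-1}}K_1(P_B)\longrightarrow K_1((\Q_B)_\infty\cap A')\xrightarrow{\ \partial\ }K_0(C_B).
    \end{equation}
    Here the middle map comes from the inclusion as constant sequences, and $\partial$ is the index map of the commutant extension.
\end{defn}

Our sign convention is that $\partial[u]_1=[1-V^*V]_0-[1-VV^*]_0$ when $u$ lifts to a partial isometry $V$. Reparametrizations $\eta$ and unital \sh s $f:B\to D$ induce morphisms of commutant extensions, and $\eta^*$ fixes $P_B$. Naturality of $\partial$ and $\Theta$ therefore gives
\begin{equation}\label{eq:natural}
    K_0(\eta^*)\circ\ind=\ind,\qquad K_0(f)\circ\ind=\ind\circ KK(A,f).
\end{equation}

\begin{prop}\label{prop:indexofmap}
    Every \sh\ $\varphi:A\to\K_B$ is represented by a projection in $C_B$, and each such projection $p$ satisfies $[p]_0=\ind[\varphi]$.
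\end{prop}
\begin{proof}
By Lemma \ref{lem:represents}.a), it suffices to find one projection with both properties. Let $X:=\varphi(1)\Hb_B$, and let $\rho:=\varphi^\infty\oplus\pi$ act on $Y:=(X\oplus X\oplus\cdots)\oplus\Hb_B$. Let $S$ be the backward shift on the copies of $X$ and the identity on $\Hb_B$. Let $j:\Hb_B\to Y$ be the compact operator which sends $\xi$ to $\varphi(1)\xi$ in the first copy of $X$. Then $S$ commutes with $\rho(A)$, and
\begin{equation}
    SS^*=1,\qquad 1-S^*S=jj^*,\qquad j^*j=\varphi(1),\qquad\rho(a)j=j\varphi(a).
\end{equation}
The cycle $(\rho,\rho,S)$ is the sum of $(\varphi,0,0)$ and a degenerate cycle. Take unitaries $U_n:Y\to\Hb_B$ from Theorem \ref{thm:Kasparov}, and put $v_n:=U_nSU_n^*$. By \eqref{eq:perturb}, we have $[\varphi]=[\pi,v_1]$.

The sequence $V:=(v_n)_n$ is a coisometry in $(\M_B)_\infty\cap A'$, and $p:=1-V^*V\in C_B$ represents $\varphi$ by means of $w:=(U_nj)_n$. Moreover, $V=Wv_1W^*$ for the unitary $W:=(U_nU_1^*)_n\in(\M_B)_\infty$. Each $U_nU_1^*$ commutes with $A$ modulo $\K_B$, so the images of $V$ and $v_1$ are conjugate unitaries in $(\Q_B)_\infty\cap A'$. They therefore have the same index, that is, $[p]_0=\ind[\varphi]$.
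\end{proof}

\begin{prop}\label{prop:kernel}
    If $\alpha\in KK(A,B)$ and $\ind(\alpha)=0$, then $\alpha$ vanishes in $KL(A,B)$.
\end{prop}
\begin{proof}
Let $E\subseteq(\M_B)_\infty\cap A'$ be the preimage of $P_B$. The extension $0\to C_B\to E\to P_B\to0$ has index map $\ind\circ\,\Theta$. By exactness in $K$-theory, $\alpha=\Theta([u]_1)$ for some $u\in M_m(P_B)$ which lifts to a unitary $V\in M_m(E)$.

Since $V$ differs from a constant lift of $u$ by an element of $M_m(\K_B)_\infty$, it is represented by a sequence $(v_n)_n$ in $M_m(\M_B)$ all of whose terms lift $u$. After discarding finitely many terms and replacing $v_n$ by $v_n|v_n|^{-1}$, we may assume that the $v_n$ are unitaries. Set $\rho_n:=\Ad(v_n)\circ\pi^m$ for $n\in\N$, and $\rho_\infty:=\pi^m$. For each $a\in A$, the operators $\rho_n(a)-\pi^m(a)$ are compact and tend to zero. Hence the triples $(\rho_n,\pi^m,1)$, for $n\in\Nbar$, form a cycle over $C(\Nbar,B)$. Its value at $n\in\N$ is isomorphic to $(\pi^m,\pi^m,v_n)$, which has class $\alpha$, and its value at $\infty$ is degenerate. This is \eqref{eq:KL} with $\beta=0$.
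\end{proof}

\section{Classification}\label{sec:classification}

We now apply Cuntz's theorem. Existence is proved first, and for a class of codomains which includes $C(\Nbar,B)$, since that case is used in the proof of uniqueness.

\subsection{Existence of embeddings}
The next lemma is Gabe's intertwining by reparametrization (\cite[Theorem 4.3]{GabeTwo}, modeled on \cite[Proposition 1.3.7]{Phi}), phrased for projections.

\begin{lemma}\label{lem:intertwining}
    Let $B$ be unital, and let $p\in C_B$ be a projection with $p\sim\eta^*(p)$ in $C_B$ for every reparametrization $\eta$. Then $p$ represents a \sh\ $A\to\K_B$.
\end{lemma}
\begin{proof}
Lift $p$ to a sequence of projections $(p_n)_n$. With $\inf\emptyset:=\infty$, put
\begin{equation}
    d(m,n):=\inf\Big\{\sum_{j=1}^\infty2^{-j}\|[a_j,v]\|\ \Big|\ v\in\K_B,\ v^*v=p_m,\ vv^*=p_n\Big\}.
\end{equation}
The hypothesis gives $d(m,\eta(m))\to0$ for every $\eta$. As the values $\eta(m)\geq m$ can be chosen freely, $\sup_{n\geq m}d(m,n)\to0$. We can thus find $n_1<n_2<\cdots$ and partial isometries $v_k$ from $p_{n_k}$ to $p_{n_{k+1}}$ with $\|[a_j,v_k]\|\leq2^{j-k}$ for all $j$ and $k$.

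Define $w_1:=p_{n_1}$ and $w_{k+1}:=v_kw_k$. Then $w_k$ is a partial isometry from $p_{n_1}$ to $p_{n_k}$, and
\begin{equation}
    \|w_{k+1}^*a_jw_{k+1}-w_k^*a_jw_k\|=\|w_{k+1}^*[a_j,v_k]w_k\|\leq2^{j-k}.
\end{equation}
By density, $\varphi(a):=\lim_kw_k^*aw_k\in\K_B$ exists for all $a\in A$. Put $w:=(w_k)_k\in(\K_B)_\infty$ and $\eta(k):=n_k$. Then $w^*aw=\varphi(a)$, and $ww^*=\eta^*(p)$ commutes with $A$, so $aw=w\varphi(a)$. It follows that $\varphi$ is a \sh\ represented by $\eta^*(p)$. By Lemma \ref{lem:represents}.a), it is also represented by $p$.
\end{proof}

\begin{prop}\label{prop:existence}
    Suppose $A$ is exact, and $D$ is a unital \ca\ with a simple, purely infinite $C^*$-subalgebra containing $1_D$. Let $g\in K_0(C_D)$ be fixed by all reparametrizations. Then there is a large projection $p\in C_D$ of class $g$ which represents an embedding $\varphi:A\to\K_D$. If $[\varphi(1)]_0=[1_D]_0$, then $p$ also represents a unital embedding $A\to D$.
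\end{prop}
\begin{proof}
By Proposition \ref{prop:large} and Corollary \ref{cor:extension}.b), $C_D$ contains a large projection. By Theorem \ref{thm:Cuntz}, it contains a large projection $p$ of class $g$. Every $\eta^*(p)$ is again large and of class $g$, so $\eta^*(p)\sim p$ by the same theorem. Lemma \ref{lem:intertwining} shows that $p$ represents a \sh\ $\varphi:A\to\K_D$, say by means of $w$. It is injective by Lemma \ref{lem:represents}.b).

In $(\K_D)_\infty$, the projection $\varphi(1)$ is equivalent to $p$, which is large there by Corollary \ref{cor:extension}.b). Hence $\varphi(1)\oplus\varphi(1)\precsim\varphi(1)$ and $1_D\precsim\varphi(1)$ over $(\K_D)_\infty$. These relations lift to $\K_D$, so $\varphi(1)$ is large in $\K_D$. So is $1_D$. If their classes agree, Theorem \ref{thm:Cuntz} gives $t\in\K_D$ with $t^*t=1_D$ and $tt^*=\varphi(1)$. Then $p$ represents the unital embedding $t^*\varphi(\cdot)t:A\to D$ by means of $wt$.
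\end{proof}

\begin{cor}\label{cor:existence}
    Suppose $A$ is nuclear, $D$ is as above and $\kappa\in KK(A,D)$ is unital. Then there is a unital embedding $A\to D$ which is represented by a large projection of class $\ind(\kappa)$. It has the same $KL$-class as $\kappa$.
\end{cor}
\begin{proof}
By \eqref{eq:natural}, Proposition \ref{prop:existence} applies to $g:=\ind(\kappa)$. Any \sh\ $\varphi$ represented by the resulting projection satisfies $\ind[\varphi]=\ind(\kappa)$ by Proposition \ref{prop:indexofmap}. It therefore has the same $KL$-class as $\kappa$, by Proposition \ref{prop:kernel}. In particular $[\varphi(1)]_0=[1_D]_0$, so the last part of Proposition \ref{prop:existence} applies.
\end{proof}

\subsection{Classification of embeddings}
The use of an existence theorem over $C(\Nbar,B)$ to obtain uniqueness from equality in $KL$ follows \cite[\S8]{GabeInf}; see also \cite{Dad}.

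\begin{proof}[Proof of Theorem \ref{intro:KL}]
Existence: lift the given element to $KK(A,B)$, and apply Corollary \ref{cor:existence} with $D=B$.

Uniqueness: let $\varphi,\psi:A\to B$ be unital embeddings with the same $KL$-class. By Proposition \ref{prop:indexofmap}, they are represented by projections $p_\varphi,p_\psi\in C_B$ of classes $\ind[\varphi]$ and $\ind[\psi]$. These projections are faithful by Lemma \ref{lem:represents}.b), and hence large by Proposition \ref{prop:large}.

Put $D:=C(\Nbar,B)$, and choose $\kappa\in KK(A,D)$ with $\kappa_n=[\varphi]$ for $n\in\N$ and $\kappa_\infty=[\psi]$. It is unital by \eqref{eq:K0}. Corollary \ref{cor:existence} gives a unital \sh\ $\Phi:A\to D$ represented by a large projection $p\in C_D$ of class $\ind(\kappa)$. For each $n\in\Nbar$, the projection $\ev_n(p)\in C_B$ represents $\Phi_n:=\ev_n\circ\,\Phi$. It is large by Corollary \ref{cor:extension}.b), and has class $\ind(\kappa_n)$ by \eqref{eq:natural}. Theorem \ref{thm:Cuntz} now gives
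\begin{equation}
    \ev_n(p)\sim p_\varphi\quad(n\in\N),\qquad \ev_\infty(p)\sim p_\psi.
\end{equation}
By parts a) and c) of Lemma \ref{lem:represents}, $\Phi_n\approx_u\varphi$ for all $n\in\N$, and $\Phi_\infty\approx_u\psi$. Since $\Phi_n\to\Phi_\infty$ pointwise in norm, $\varphi\approx_u\psi$.

Conversely, suppose $\Ad(u_n)\circ\varphi\to\psi$ pointwise for unitaries $u_n\in B$. These maps and their limit form a \sh\ $A\to C(\Nbar,B)$, whose class identifies $[\varphi]$ with $[\psi]$ in $KL(A,B)$.
\end{proof}

\subsection{Corollaries}

\begin{proof}[Proof of Theorem \ref{intro:KP}]
a) Combine Theorem \ref{intro:KL} with Theorem \ref{thm:UCT}.a).

b) Let $\kappa$ be invertible and unital. Then $\kappa^{-1}$ is unital as well, so Theorem \ref{intro:KL}.a) gives unital embeddings $\varphi:A\to B$ and $\psi:B\to A$ with the $KL$-classes of $\kappa$ and $\kappa^{-1}$. Both compositions have the $KL$-class of the identity. By Theorem \ref{intro:KL}.b), $\psi\circ\varphi\approx_u\id_A$ and $\varphi\circ\psi\approx_u\id_B$. For separable algebras, these two relations imply that $\varphi$ is approximately unitarily equivalent to an isomorphism, by Elliott's intertwining (\cite[Corollary 2.3.4]{Ror}). This isomorphism has the same $KL$-class as $\varphi$.

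c) Combine b) with Theorem \ref{thm:UCT}.b), noting that the $KL$-class determines the map on $K_*$.
\end{proof}

For the Geneva theorems, we need only the classical facts about Cuntz algebras. Both $\Otwo$ and $\Oinf$ are unital Kirchberg algebras, and they satisfy the UCT because they are stably isomorphic to crossed products of AF algebras by $\mathbb Z$ (\cite{Cun77,RS}). Moreover, $K_*(\Otwo)=0$, and the unital map $\mathbb C\to\Oinf$ is an isomorphism on $K_*$ (\cite{Cun81}). By the UCT, $\Otwo$ is $KK$-equivalent to $0$ and $\mathbb C\to\Oinf$ is a $KK$-equivalence.

\begin{proof}[Proof of Corollary \ref{intro:Geneva}]
a) Apply Proposition \ref{prop:existence} with $D=\Otwo$ and $g=0$. The condition on the unit holds because $K_0(\Otwo)=0$. This argument does not involve $KK$-theory.

b) and c) If $A$ is simple and nuclear, then $A\otimes\Otwo$ and $A\otimes\Oinf$ are simple and purely infinite (\cite[Proposition 4.1.8 and Theorem 4.1.10]{Ror}), so they are unital Kirchberg algebras. Both $\Otwo$ and $A\otimes\Otwo$ are $KK$-equivalent to $0$, so $0\in KK(\Otwo,A\otimes\Otwo)$ is invertible and unital. The class of $\id_A\otimes1:A\to A\otimes\Oinf$ is also invertible and unital. Both statements now follow from Theorem \ref{intro:KP}.b).
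\end{proof}

\end{document}
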